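\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\Si}{\Sigma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

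\begin{document}
\begin{center}
\LARGE\bf The classification of outer actions of centrally amenable quantum groups on the hyperfinite II$_1$ factor
\end{center}

\begin{center}
{\bf Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
\noindent We prove Ocneanu's uniqueness theorem for locally compact quantum groups. Let $(M,\de)$ be a second countable locally compact quantum group of Kac type which is centrally amenable. This is a F\o lner condition on the Drinfeld double, and for a locally compact group it is ordinary amenability. We show that any two outer actions of $(M,\de)$ on the hyperfinite II$_1$ factor $\cR$ are cocycle conjugate, and that such an action exists if and only if $(M,\de)$ is co-amenable. Here outer means that $\cR$ has trivial relative commutant in the crossed product. So the irreducible depth~2 inclusion $\cR\subset M\ltimes\cR$ is determined by the quantum group. No discreteness, compactness or unimodularity is assumed.
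\end{abstract}

\section*{Introduction}
By the work of Enock and Nest \cite{EN} and of Vaes \cite{V1}, the regular, irreducible, depth~2 inclusions of factors are exactly the inclusions produced by outer actions of locally compact quantum groups. As in \cite{V1}, we call an action on a factor outer when the factor has trivial relative commutant in the crossed product. Later authors say strictly outer. Once the quantum group has been recognized as an invariant of the inclusion, one wants to know when it is a complete invariant. The basic case is that of the hyperfinite II$_1$ factor $\cR$.

For discrete groups the answer is classical. After the work of Connes \cite{C1} and Jones \cite{J1}, Ocneanu \cite{O} proved that a countable amenable group has a unique outer action on $\cR$ up to cocycle conjugacy. Amenability cannot be dropped \cite{J2}. Masuda and Tomatsu \cite{MT1} proved uniqueness for amenable discrete Kac algebras and their compact duals, and Popa \cite{P} classified amenable subfactors of finite index. Continuous symmetries proved to be much harder. The case of $\R$ was settled only recently by Houdayer and Marrakchi \cite{HM}, using the classification of Rohlin flows \cite{MT2}. See \cite{N} for groups with a compact open subgroup. For general quantum groups Vaes \cite{V2} showed that an outer action on an injective factor forces co-amenability, and he constructed such actions in several cases. We do not know of a classification theorem for a general class of quantum groups beyond the discrete and compact ones.

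In this paper we prove such a theorem. A centrally amenable locally compact quantum group of Kac type has at most one outer action on $\cR$ up to cocycle conjugacy, and it has one exactly when it is co-amenable (theorem~\ref{main}). The theorem applies to amenable locally compact groups and their duals, and to amenable discrete Kac algebras and their duals. In particular it contains the uniqueness theorems for actions on $\cR$ just mentioned, and its proof uses none of them.

The usual tools are not available here. Two actions of a quantum group have no tensor product, so one cannot split off a model action. There is no induced action on central sequences, and no structure theory which would reduce the problem to special cases. We replace all this by one comparison result (proposition~\ref{compare}). It says that two almost invariant projections are joined by an almost invariant partial isometry, as soon as they define the same state on the relative commutant of an injective algebra of fixed points. We apply it to the stabilized action given by the biduality theorem, where outerness allows us to compute two such relative commutants. The first gives approximate vanishing of cohomology (section~\ref{cohom}). The second shows that any two outer actions are approximately conjugate, and uniqueness follows by intertwining (section~\ref{unique}). A third application gives the existence of the action (section~\ref{exist}).

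Several ingredients come from earlier work. The comparison result is in the spirit of the Connes--St\o rmer transitivity theorem \cite{CS} and of Haagerup's passage from a family of approximate intertwiners to a single one \cite{H2}. Averaging in the predual norm is central in Haagerup's work on the bicentralizer \cite{H1}, and the analogy between bicentralizers and group actions is developed in \cite{HM}. We use Connes' joint distribution trick \cite{C2} and the intertwining scheme of Evans and Kishimoto \cite{EK}. The infinite tensor product actions of section~\ref{exist} are modelled on those of \cite{V2}. The choice of states which makes them outer follows the construction of random walks with trivial boundary in \cite{KaV}.

The restriction to Kac type is forced for outer actions on a II$_1$ factor, see \cite{V2}. We do not treat actions on type III factors, and we do not prove that central amenability is necessary for uniqueness.

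\section*{Definitions and notations}
All von Neumann algebras other than ultraproducts have separable predual. We use the notations of \cite{V1} and \cite{KV} for a locally compact quantum group $(M,\de)$. So $M$ acts standardly on $H$, the dual is $(\hat M,\hat\de)$, the unitary antipode is $R$, the flip maps are $\sigma$ and $\Si$, and
$$\de(a)=W^*(1\ot a)W=V(a\ot1)V^*\quad\text{for all } a\in M,$$
with $W\in M\ot\hat M$ and $V\in\hat M'\ot M$. Throughout, $(M,\de)$ is \emph{of Kac type}, by which we mean that its scaling group is trivial. The only consequence of co-amenability that we need is the existence of a net of normal states $\mu_j$ on $\hat M$ such that $\|(\nu\ot\mu_j)\hat\de-\mu_j\|\to0$ for every normal state $\nu$, see \cite{BT}.

A \emph{corepresentation} on $K$ is a unitary $Y\in M\ot B(K)$ with $(\de\ot\io)(Y)=Y_{23}Y_{13}$. Examples are $W^*$, $\Si V^*\Si$ and products $Y_{12}Y'_{13}$ of corepresentations. If $Y=(y_{ij})$, then $R(y_{ij})=y_{ji}^*$, so $\bar Y=(y_{ij}^*)$ is a corepresentation on $\bar K$. By \cite{BDS}, an isometry $Y\in M\ot B(K)$ for which $(\de\ot\io)(Y)$ equals $Y_{23}Y_{13}$ or $Y_{13}Y_{23}$ is automatically unitary.

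An \emph{action} on $N$ is a normal, unital, injective $*$-homomorphism $\al:N\to M\ot N$ with $(\io\ot\al)\al=(\de\ot\io)\al$. For $\om\in M_*$ and for a normal representation $\pi$ of $M$ we write
$$\al_\om=(\om\ot\io)\al,\qquad \al^\pi=(\pi\ot\io)\al,\qquad Y^\pi=(\pi\ot\io)(Y).$$
The crossed product is $M\ltimes N=(\al(N)\cup\hat M\ot1)''$, and $\al$ is \emph{outer} if $\al(N)'\cap M\ltimes N=\C$. An $\al$-\emph{cocycle} is a unitary $c\in M\ot N$ with $(\de\ot\io)(c)=c_{23}(\io\ot\al)(c)$. Two actions $\al,\be$ are \emph{cocycle conjugate} if $(\io\ot\theta)\be=\Ad c\circ\al\circ\theta$ for an isomorphism $\theta$ and an $\al$-cocycle $c$.

Traces are normal, semifinite and faithful, and $\tau$ is the tracial state of a II$_1$ factor. If $\al$ leaves a trace $\Tr$ invariant, its unitary implementation $U_\al$ on $H\ot L^2(N)$ is determined by
\begin{equation}\label{impl}
\bigl(U_\al(\ze\ot y)\bigr)\cdot z=\al(y)(\ze\ot z)\quad\text{for } y,z\in N\cap L^2(N),
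\end{equation}
where the dot is right multiplication. It is a corepresentation and $\al(x)=U_\al(1\ot x)U_\al^*$. For a corepresentation $Y$ on $K$, the action $\Ad Y:x\mapsto Y(1\ot x)Y^*$ preserves the trace of $B(K)$, and its implementation on $K\ot\bar K$ is $Y_{12}\bar Y_{13}$.

A \emph{Markov map} on $(Q,\Tr)$ is a normal, unital, completely positive, trace preserving map $\Phi:Q\to Q$. For $y\in L^2(Q)$ we put
$$\|y\|_\Phi^2=2\|y\|_2^2-2\operatorname{Re}\langle\Phi(y),y\rangle .$$
We keep this notation for the amplifications $\Phi\ot\io$, so that $\|y\|_\Phi^2=\sum\|y_{ij}\|_\Phi^2$ for a matrix $y$. The properties of this seminorm are collected in proposition~\ref{markov} of the appendix and will be used freely. Its square is affine in $\Phi$. If $\Phi=\Ad t$ for a unitary $t$, then $\|y\|_\Phi=\|ty-yt\|_2$.

We fix a unit vector $\ze_0\in H$ which is cyclic for $M'$, and we put $\om_0=\om_{\ze_0}$. For a trace preserving action $\al$ we write $\|\cdot\|_\al$ for the seminorm of the Markov map $\al_{\om_0}$. Then
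$$\|y\|_\al=\|(U_\al-1)(\ze_0\ot y)\|.$$
Since $U_\al$ commutes with $M'\ot1$, every bounded net in $L^2(N)$ satisfies
\begin{equation}\label{allvec}
\|y_i\|_\al\to0\quad\Longrightarrow\quad\|(U_\al-1)(\ze\ot y_i)\|\to0\ \text{ for all }\ze\in H.
\end{equation}

\section{Centrally amenable quantum groups}
In this section we introduce our amenability condition and state the main theorem. We ask for vectors which are almost invariant under translation and, at the same time, almost central.

\begin{definition}\label{amen}
We call $(M,\de)$ centrally amenable if there exist a separable Hilbert space $L$, commuting normal unital representations $\pi,\pi'$ of $M$ on $L$ and a corepresentation $X$ on $L$ satisfying
\begin{equation}\label{cov}
X(1\ot\pi'(a))X^*=(\io\ot\pi')\de(a),\qquad X^*(1\ot\pi(a))X=(\io\ot\pi)\sigma\de(a)
\end{equation}
for all $a\in M$, together with a net of unit vectors $\eta_i\in L$ such that
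\begin{itemize}
\item[\rm(A1)] $\|X(\ze\ot\eta_i)-\ze\ot\eta_i\|\to0$ for all $\ze\in H$;
\item[\rm(A2)] $\|Y^\pi Y^{\pi'}(\eta_i\ot k)-\eta_i\ot k\|\to0$ for every corepresentation $Y$ on a Hilbert space $K$ and all $k\in K$.
\end{itemize}
\end{definition}

There are two natural solutions of (\ref{cov}). The first is $L=H\ot H$, with $\pi(a)=a\ot1$, $\pi'(a)=1\ot a$ and $X=W_{13}^*(\Si V^*\Si)_{12}$. The unitaries in (A1) and (A2) are then the two halves of the regular representation of the Drinfeld double \cite{BV}, and the condition expresses the amenability of the double. We will not use this interpretation.

The second is $L=H$, with $\pi(a)=a$, $\pi'(a)=JR(a)^*J$ and $X=\Si V^*\Si$. Here (\ref{cov}) follows from the formula $\Si V^*\Si=(1\ot\hat JJ)W^*(1\ot J\hat J)$, and (A1) is the usual Reiter condition. This gives the following examples.
\begin{itemize}
\item If $a\eta=Ja^*J\eta$ for all $a\in M$, then $\sum_jy_{ij}\pi'(y_{jk})\eta=\sum_jy_{ij}y_{kj}^*\eta=\delta_{ik}\eta$. So (A2) holds exactly for such vectors. Hence amenable locally compact groups and compact Kac algebras are centrally amenable. So are amenable discrete Kac algebras, by the F\o lner condition of \cite{Ky}.
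\item For the dual of a locally compact group $G$, (A1) holds if the supports of the $\eta_i\in L^2(G)$ shrink to the identity. Condition (A2) holds if the $\eta_i$ are asymptotically invariant under conjugation. Such vectors exist when $G$ is amenable \cite{LR}.
\end{itemize}

\begin{theorem}\label{main}
Let $(M,\de)$ be a centrally amenable locally compact quantum group of Kac type.
\begin{enumerate}
\item Any two outer actions of $(M,\de)$ on $\cR$ are cocycle conjugate.
\item An outer action of $(M,\de)$ on $\cR$ exists if and only if $(M,\de)$ is co-amenable.
\end{enumerate}
\end{theorem}

The inclusion of a factor in a crossed product has depth~2 \cite[5.10]{V1}. Its isomorphism class does not change when the action is perturbed by a cocycle \cite[proof of 4.2]{V1}. So we get the following.

\begin{corollary}
For $(M,\de)$ as above, all irreducible depth~2 inclusions $\al(\cR)\subset M\ltimes\cR$ given by outer actions $\al$ of $(M,\de)$ on $\cR$ are isomorphic.
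\end{corollary}

For the rest of the paper we fix $(M,\de)$ and $L,\pi,\pi',X$ as in definition~\ref{amen}. Applying (\ref{cov}) to the first leg of a corepresentation $Y$ gives the absorption formula
\begin{equation}\label{fell}
Y_{13}X_{12}=(Y^{\pi'}_{23})^*\,X_{12}\,Y^{\pi'}_{23}.
\end{equation}

\section{Outer actions and their stabilization}
We first draw two consequences from the results of \cite{V1}. See also \cite{V2}.

\begin{lemma}\label{outer}
An action $\be$ on a factor $N$ is outer if and only if $\be(N)'\cap(B(H)\ot N)=M'\ot1$. In that case
$$(M\ltimes N)'\cap(B(H)\ot N)=\C\quad\text{and}\quad\be^\pi(N)'\cap(B(L)\ot N)=\pi(M)'\ot1.$$
\end{lemma}
\begin{proof}
The proof of \cite[6.2]{V1} derives from outerness alone both the first displayed formula and the equality $(\be(N)\cup1\ot N')''=M\ot B(L^2(N))$. Taking commutants, before and after applying $\pi\ot\io$, gives the other two formulas. The same proof shows that the crossed product meets $M'\ot1$ in the scalars, which gives the converse.
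\end{proof}

By this criterion, outerness is preserved by cocycle perturbation and by taking the tensor product with a factor on which the action is trivial.

\begin{lemma}\label{trace}
An outer action $\be$ on a II$_1$ factor $N$ leaves $\tau$ invariant.
\end{lemma}
\begin{proof}
Let $\tilde J$ and $\tilde\nabla$ be the modular objects of the dual weight of $\tau$, acting on $H\ot L^2(N)$. By \cite[3.7 and 3.8]{V1}, $\tilde\nabla^{it}$ commutes with $\be(N)$ and with $\tilde J\be(N)\tilde J=1\ot N'$. So $\tilde\nabla^{1/2}=S\ot1$ with $S$ affiliated with $M'$. Put $\hat T=\hat J\hat\nabla^{1/2}$. By \cite[3.11]{V1},
$$\tilde J\be(x^*)(S\ze\ot1)=\hat T\ze\ot x$$
for all $x\in N$ and all $\ze$ in the domain of $\hat T$. Taking $x=1$ we get $\|S\ze\|=\|\hat T\ze\|$ and $\tilde J(H\ot1)=H_0\ot1$, where $H_0$ is the closure of the set of these vectors $S\ze$. Because $\tilde J^2=1$ we must have $H_0=H$. Taking norms in the formula now gives $(\om_\xi\ot\tau)\be(xx^*)=\|\xi\|^2\tau(xx^*)$ for all $\xi\in H$.
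\end{proof}

Let $\be$ be a trace preserving outer action on an injective semifinite factor $N$. We define the \emph{stabilized action} $\ga$ on $Q=B(L)\ot N$ by
$$\ga(z)=X_{12}\,(\sigma\ot\io)(\io\ot\be)(z)\,X_{12}^*.$$
It is a cocycle perturbation of an amplification of $\be$. So it is outer, and it preserves the trace of $Q$. We also define the normal embedding
$$m:\pi(M)'\ot N\to Q:\quad m(z)=U_\be^\pi\,z\,(U_\be^\pi)^*.$$
Then $m(b\ot x)=(b\ot1)\be^\pi(x)$.

\begin{proposition}\label{stab}
\begin{enumerate}
\item The fixed point algebra $Q^\ga$ is injective, contains $\be^\pi(N)$ and satisfies $(Q^\ga)'\cap Q=\C$.
\item If $A\subset N$ is a unital matrix algebra, then $\be^\pi(A'\cap N)'\cap Q=m(\pi(M)'\ot A)$.
\item If $\al$ is any action on $N$, then $T_\al=m\circ\al^{\pi'}:N\to Q$ satisfies $\ga T_\al=(\io\ot T_\al)\al$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the second formula of (\ref{cov}),
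$$(\sigma\ot\io)(\io\ot\be)\be^\pi(x)=\bigl((\io\ot\pi)\sigma\de\ot\io\bigr)\be(x)=X_{12}^*(1\ot\be^\pi(x))X_{12}.$$
So $\ga$ fixes $\be^\pi(N)$. With the first formula of (\ref{cov}) we then get, on $M\ot N$,
$$\ga\circ m\circ(\pi'\ot\io)=\bigl(\io\ot m(\pi'\ot\io)\bigr)(\de\ot\io).$$
Composing with $\al$ gives the third statement. The second statement follows from lemma~\ref{outer}, because $Q=\be^\pi(A)\ot(\be^\pi(A)'\cap Q)$.

By (A1), a cluster point of the states $\om_{\eta_i}\circ\pi'\circ R$ is a right invariant mean on $M$. Slicing $\ga$ with this mean gives a conditional expectation of $Q$ onto $Q^\ga$. So $Q^\ga$ is injective.

Finally, amplify $\ga$ to $B(H)\ot Q$ and perturb it by the cocycle $\Si V^*\Si\ot1$. By \cite[2.6 and 2.7]{V1}, the fixed point algebra of the resulting action is $M\ltimes Q$. This has trivial relative commutant by lemma~\ref{outer}. By (\ref{fell}) with $Y=\Si V^*\Si$, the perturbed action is conjugate to the unperturbed one, whose fixed point algebra is $B(H)\ot Q^\ga$. So $(Q^\ga)'\cap Q=\C$.
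\end{proof}

\section{Comparison of almost invariant projections}
The next result is our main tool. It is essential that $\delta$ depends only on $\eps$.

\begin{proposition}\label{compare}
For every $\eps>0$ there is a $\delta>0$ with the following property. Let $\Phi$ be a Markov map on a semifinite factor $(Q,\Tr)$, and let $P\subset Q$ be a unital injective von Neumann subalgebra which is fixed pointwise by $\Phi$. Let $e,f\in Q$ be projections of trace $1$ such that
$$\|e\|_\Phi<\delta,\qquad\|f\|_\Phi<\delta,\qquad\Tr(ez)=\Tr(fz)\ \text{ for all }z\in P'\cap Q.$$
Then there is a $w\in Q$ with $w^*w=e$, $ww^*=f$ and $\|w\|_\Phi<\eps$.
\end{proposition}
\begin{proof}
We first construct a family of almost invariant elements of $fQe$. By proposition~\ref{mart} of the appendix there are unitaries $u_1,\dots,u_k\in P$ such that the rows
$$a=k^{-1/2}(u_1e,\dots,u_ke),\qquad a'=k^{-1/2}(u_1f,\dots,u_kf)$$
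satisfy $\|D-D'\|_1<\delta$, where $D=aa^*$ and $D'=a'a'^*$. Because $\Phi$ is a $P$-bimodule map, $\|a\|_\Phi=\|e\|_\Phi$ and $\|a'\|_\Phi=\|f\|_\Phi$.

Consider the polar decomposition $(a,a')=(D+D')^{1/2}(b,b')$ of the row of length $2k$. The lower left $k\times k$ block of $|(a,a')|$ is
$$y=b'^*(D+D')^{1/2}b=a'^*b=b'^*a.$$
Its entries lie in $fQe$, and $\|y\|_\Phi^2\le2\|(a,a')\|_\Phi^2\le4\delta^2$. We have $y^*y=b^*D'b$ and $a^*a=b^*(D+D')b$. Hence
$$y^*y\le a^*a\quad\text{and}\quad\|y^*y-\tfrac12a^*a\|_1\le\tfrac12\|D-D'\|_1.$$
The same holds for $yy^*$ and $a'^*a'$. The diagonal entries of $a^*a$ add up to $e$, and those of $a'^*a'$ add up to $f$. So the entries $y_i$ of $y$ satisfy
\begin{equation}\label{family}
\begin{gathered}
\textstyle\sum y_i^*y_i\le e,\qquad\sum y_iy_i^*\le f,\qquad\sum\|y_i\|_\Phi^2\le4\delta^2,\\
\textstyle\|\sum y_i^*y_i-\frac12e\|_1\le\delta,\qquad\|\sum y_iy_i^*-\frac12f\|_1\le\delta .
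\end{gathered}
\end{equation}

Suppose now that the proposition fails for some $\eps$. Take counterexamples $(Q_n,\Phi_n,P_n,e_n,f_n)$ for $\delta=1/n$, and families $(y_{n,i})_i$ as in (\ref{family}). Put $p_n=e_n\vee f_n$ and form the finite von Neumann algebra $\cQ_0$ of proposition~\ref{signs}. It contains $e=(e_n)$ and $f=(f_n)$. Let $z=(z_n)$ be in the center of $\cQ_0$. Proposition~\ref{signs}, applied to the maps $y\mapsto[y,z_n]$, gives $\lim_\cU\sum_i\|[y_{n,i},z_n]\|_2^2=0$. By (\ref{family}) and the Cauchy--Schwarz inequality,
$$\tfrac12\lim_\cU\Tr\bigl(z_n(e_n-f_n)\bigr)=\lim_\cU\sum_i\Tr\bigl(y_{n,i}^*[y_{n,i},z_n]\bigr)=0.$$
So $e$ and $f$ have the same center valued trace, and they are equivalent in $\cQ_0$. Because $e_n$ and $f_n$ have the same finite trace in the factor $Q_n$, a partial isometry from $e$ to $f$ can be represented by partial isometries $w_n$ from $e_n$ to $f_n$. Then $\lim_\cU\|w_n\|_{\Phi_n}=0$, which is a contradiction.
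\end{proof}

\section{Approximate cohomology and central sequences}\label{cohom}
In this section and the next one $N=\cR$. Let $\cA$ be the set of trace preserving actions on $N$. We give $\cA$ the metrizable topology of strong convergence of the unitaries $U_\al$. This is the same as weak convergence, that is, convergence of the numbers $\tau(y^*\al_\om(x))$ for $\om\in M_*$ and for $x,y$ in a $\|\cdot\|_2$-dense subset of $N$. For $u$ in the unitary group $U(N)$ we put
$$\al\cdot u=(\io\ot\Ad u^*)\circ\al\circ\Ad u .$$
This defines a right action of $U(N)$ on $\cA$.

Fix an outer action $\be$ on $N$. It belongs to $\cA$ by lemma~\ref{trace}. Replacing $X$ by $1\oplus X$, we extend $\ga$ to $\tilde Q=B(\C\oplus L)\ot N$. This algebra has $(N,\be)$ and $(Q,\ga)$ as corners. A unit vector $\eta\in L$ gives the partial isometry $s=\eta\ot1\in B(\C,L)\ot N$. It satisfies $s^*s=1_N$ and
$$\|s\|_\ga=\|(X-1)(\ze_0\ot\eta)\|.$$
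For $u\in U(N)$ put $s_u=\be^\pi(u^*)s$. Since $\ga$ fixes $\be^\pi(N)$ and $U^\pi_\be$ fixes the vector $\eta\ot1$, we have
\begin{equation}\label{state}
\|s_u\|_\ga=\|s\|_\ga,\qquad\Tr\bigl(s_us_u^*\,m(z)\bigr)=(\om_\eta\ot\tau)(z)\ \text{ for }z\in\pi(M)'\ot N.
\end{equation}

The next lemma converts right multiplication on $s_u$ into left multiplication by an element which does not depend on $u$.

\begin{lemma}\label{local}
Let $F\subset U(N)$ be finite and $\delta>0$. There exist a unit vector $\eta$ with $\|s\|_\ga<\delta$, a unital matrix algebra $A\subset N$, unitaries $t_x\in m(\pi(M)'\ot A)$ for $x\in F$ and an open neighborhood $\cV$ of $\be$ such that
$$\|t_xs_u-s_u\,uxu^*\|_2<\delta\quad\text{whenever } x\in F,\ u\in U(N)\text{ and }\be\cdot u\in\cV.$$
\end{lemma}
\begin{proof}
By (A1) and (A2) we can choose $\eta$ such that $\|s\|_\ga<\delta$ and such that $\be$ belongs to the open set
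$$\cV=\{\al\in\cA\mid\|U_\al^\pi U_\be^{\pi'}(\eta\ot x)-\eta\ot x\|<\delta/2\ \text{ for all }x\in F\}.$$
Let $\theta$ be the unitary $y\mapsto uyu^*$ on $L^2(N)$, so that $U_{\be\cdot u}=(1\ot\theta^*)U_\be(1\ot\theta)$. In $L\ot L^2(N)\subset L^2(\tilde Q)$ we compute
\begin{align*}
\be^\pi(u)\,T_\be(x)s_u&=U_\be^\pi(1\ot u)\be^{\pi'}(x)(\eta\ot u^*)\\
&=U_\be^\pi(1\ot\theta)U_\be^{\pi'}(\eta\ot x)=(1\ot\theta)U_{\be\cdot u}^\pi U_\be^{\pi'}(\eta\ot x),\\
\be^\pi(u)\,s_u\,uxu^*&=(1\ot\theta)(\eta\ot x).
\end{align*}
So $\|T_\be(x)s_u-s_uuxu^*\|_2<\delta/2$ when $\be\cdot u\in\cV$. Because $N$ is hyperfinite, Kaplansky's density theorem gives $A$ and unitaries $t_x\in m(\pi(M)'\ot A)$ with $\|(t_x-T_\be(x))s\|_2<\delta/2$. By (\ref{state}) this norm does not change when $s$ is replaced by $s_u$.
\end{proof}

\begin{proposition}\label{vanish}
Let $F\subset U(N)$ be finite and $\eps>0$. There is an open neighborhood $\cV$ of $\be$ such that every $u\in U(N)$ with $\be\cdot u\in\cV$ can be written as $u=wv$, where $w,v\in U(N)$ satisfy
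$$\|w\|_\be<\eps\quad\text{and}\quad\|vxv^*-x\|_2<\eps\ \text{ for all }x\in F.$$
\end{proposition}
\begin{proof}
Apply lemma~\ref{local} with a small $\delta$, and let $\be\cdot u\in\cV$. Let $\Phi$ be the average of the $|F|+1$ Markov maps $\ga_{\om_0}$ and $\Ad t_x$ on $Q$. Put
$$P=\be^\pi(A'\cap N),\qquad e=ss^*,\qquad f=s_us_u^*.$$
Then $\Phi$ fixes $P$ pointwise, and $\|e\|_\Phi,\|f\|_\Phi\le2\delta$. By proposition~\ref{stab}(2) and (\ref{state}), $e$ and $f$ define the same state on $P'\cap Q$.

So proposition~\ref{compare} applies. If $\delta<\eps/4$ is small enough, depending only on $\eps$ and $|F|$, we get a partial isometry $w_0$ from $e$ to $f$ with $\|w_0\|_\ga<\eps/2$ and $\|[t_x,w_0]\|_2<\eps/2$ for all $x\in F$. Then $w=s_u^*w_0s$ is a unitary in $N$ with $\|w\|_\be<\eps/2+2\delta<\eps$. Further
$$wx\approx s_u^*w_0t_xs\approx s_u^*t_xw_0s\approx uxu^*\,w,$$
with errors in $\|\cdot\|_2$ smaller than $\delta$, $\eps/2$ and $\delta$. Take $v=w^*u$.
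\end{proof}

Although $\be$ does not act on central sequences, it makes sense to ask for central sequences which are asymptotically invariant. Fix a free ultrafilter $\cU$ on the natural numbers and put
$$\cC=\{(x_n)\in N'\cap N^\cU\mid\lim\nolimits_\cU\|x_n\|_\be=0\}.$$
This is the algebra $\cQ_0$ of proposition~\ref{signs} for the constant sequence of Markov maps $\frac12\be_{\om_0}+\sum_{j\ge1}2^{-j-1}\Ad g_j$, where $(g_j)$ is dense in $U(N)$.

\begin{proposition}\label{central}
The von Neumann algebra $\cC$ is diffuse.
\end{proposition}
\begin{proof}
It is enough to show that $\cC\neq\C$. Indeed, suppose that $\cC$ contains a projection $q$ of trace $t\in(0,1)$, and let $p\in\cC$ be a non-zero projection. Reindexing a representing sequence of $q$ gives a projection $q'\in\cC$ which commutes with $p$ and satisfies $\tau(pq')=t\tau(p)$. So $p$ is not minimal.

Suppose that $\cC=\C$. Proposition~\ref{signs}, applied to $y\mapsto y-\tau(y)$, gives a finite set $F\subset U(N)$ and a $\delta>0$ with the following property. Let $(h_i)$ be a finite family in $N$ with $\sum h_i^*h_i=\sum h_ih_i^*=1$, with $\sum\|h_i\|_\be^2\le2\delta^2$ and with $\sum\|[x,h_i]\|_2^2\le2\delta^2$ for all $x\in F$. Then $\sum\|h_i-\tau(h_i)\|_2^2\le16^{-2}$.

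Take $\eta$, $A$ and $t_x$ from lemma~\ref{local} for these $F$ and $\delta$. Let $B\subset A'\cap N$ be a unital matrix algebra of dimension $k$, with an orthonormal basis of unitaries $u_1,\dots,u_k$. Put
$$a=k^{-1/2}(\be^\pi(u_1)s,\dots,\be^\pi(u_k)s),\qquad D_B=aa^*,\qquad h=|a|\in M_k(\C)\ot N.$$
Then $D_B$ is the average of $ss^*$ over the unitary group of $\be^\pi(B)$, and its support has trace at most $k$.

If $\Phi$ is $\ga_{\om_0}$ or one of the maps $\Ad(x\oplus t_x)$ on $\tilde Q$, then $\|a\|_\Phi=\|s\|_\Phi<\delta$, and so $\|h\|_\Phi^2\le2\delta^2$. Hence the entries of $h$ form a family as above. With $h_0=(\io\ot\tau)(h)\ot1$ we get $\|h-h_0\|_2\le1/16$. Since $\|h_0\|_2\le\|h\|_2=1$, this gives $\|h^2-h_0^2\|_1\le1/8$. By (\ref{state}) we have $(\io\ot\tau)(h^2)=k^{-1}1$, so that $\|h^2-k^{-1}1\|_1\le1/4$. Using the polar decomposition of $a$ we conclude that
\begin{equation}\label{flat}
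\Tr(pD_B)\le\frac{\Tr(p)}{\dim B}+\frac14\quad\text{for every projection }p\in Q.
\end{equation}

Now write $A'\cap N=M_2(\C)\ot N_1$ and let the matrix algebras $B_n$ increase to $N_1$. By (\ref{state}), $ss^*$ and $D_{M_2(\C)}$ define the same state on the range of $m$. This range contains $\be^\pi(N_1)'\cap Q$. So proposition~\ref{mart} gives
$$\|D_{B_n}-D_{M_2(\C)\ot B_n}\|_1\to0.$$
But if $p$ is the support of $D_{B_n}$, then $\Tr(pD_{B_n})=1$, while $\Tr(pD_{M_2(\C)\ot B_n})\le1/2$ by (\ref{flat}). This is a contradiction.
\end{proof}

\section{The uniqueness theorem}\label{unique}
We first prove that an outer action approximates every trace preserving action.

\begin{proposition}\label{dense}
If $\be$ is an outer action on $N=\cR$, then $\{\be\cdot u\mid u\in U(N)\}$ is dense in $\cA$.
\end{proposition}
\begin{proof}
Let $\al\in\cA$ and let $T=T_\al:N\to Q$ be the equivariant embedding of proposition~\ref{stab}. We will compress $T$ to an almost invariant corner of trace $1$ and then move this corner to $N$. Fix a finite set $F\subset U(N)$ and $\delta>0$.

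{\bf An almost central density.} Choose $\eta$ such that $\|s\|_\ga<\delta$ and $\|U_\al^\pi U_\al^{\pi'}(\eta\ot x)-\eta\ot x\|<\delta$ for all $x\in F$. Let $\rho$ be the state $\om_\eta\ot\tau$ on $\pi(M)'\ot N$. For $x\in F$, the state $\rho\circ\Ad\al^{\pi'}(x)^*$ is given by the vector $U_\al^{\pi'}(\eta\ot x)$. This vector is within $\delta$ of $(U_\al^\pi)^*(\eta\ot x)$. The latter gives the state $\rho$, because $U_\al^\pi(\pi(M)'\ot N)(U_\al^\pi)^*$ commutes with right multiplication by $x$. So
$$\|\rho\circ\Ad\al^{\pi'}(x)^*-\rho\|<2\delta.$$

Let the matrix algebras $A_n$ increase to $N$, and let $D_n$ be the average of $ss^*$ over the unitary group of $\be^\pi(A_n)$. Then $0\le D_n\le1$ and $\Tr(D_nm(\cdot))=\rho$. Writing $D_n=aa^*$ as in the previous proof we get $\|D_n^{1/2}\|_\ga\le\sqrt2\,\delta$. If $t$ is a unitary in $\pi(M)'\ot A_k$, then $m(t)$ commutes with $\be^\pi(A_k'\cap N)$. So propositions~\ref{mart} and \ref{stab}(2) give
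$$\limsup_n\|m(t)D_nm(t)^*-D_n\|_1\le\|\rho\circ\Ad t^*-\rho\|.$$
Replacing $t$ by another unitary $t'$ changes each side by at most $2\rho(|t-t'|^2)^{1/2}$. Hence the inequality holds for all unitaries in $\pi(M)'\ot N$, and in particular for $\al^{\pi'}(x)$. By the Powers--St\o rmer inequality, $D=D_n$ satisfies $\|[T(x),D^{1/2}]\|_2^2<2\delta$ for all $x\in F$ when $n$ is large.

Let $\Phi$ be the average of $\ga_{\om_0}$ and the maps $\Ad T(x)$, $x\in F$. We have shown that $\|D^{1/2}\|_\Phi$ can be made arbitrarily small.

{\bf A projection of trace one.} By proposition~\ref{markov}(3), the projection $d(D^{1/2})\in Q\ot L^\infty[0,1]$ has trace $1$ and small $\Phi$-seminorm. Approximate it in $\|\cdot\|_2$ by a finite sum $d=\sum_jd_j\ot1_{I_j}$, where the $d_j\in Q$ are projections of finite trace and the $I_j$ are disjoint intervals. By proposition~\ref{central} there are central sequences of projections $(p_{j,n})_n$ in $N$, orthogonal for different $j$, such that $\tau(p_{j,n})=|I_j|$ and $\|p_{j,n}\|_\be\to0$.

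Put $q_{j,n}=1\ot p_{j,n}\in Q$ and $g_n=\sum_jq_{j,n}d_j$. As $n\to\infty$, the $q_{j,n}$ asymptotically commute with every element of $L^2(Q)$ and converge weakly to $|I_j|$. Moreover $\ga(q_{j,n})-1\ot q_{j,n}\to0$ strongly. Therefore
$$\langle\Phi(q_{j,n}d_j),q_{k,n}d_k\rangle\to\delta_{jk}|I_j|\,\langle\Phi(d_j),d_j\rangle .$$
So $\|g_n\|_\Phi\to\|d\|_\Phi$ and $\Tr(g_n)\to\Tr(d)$, and the $\|\cdot\|_2$-distance from $g_n$ to the set of projections tends to $0$. After a small perturbation we obtain a projection in $Q$ with trace $1$ and arbitrarily small $\Phi$-seminorm.

Varying $F$, we get a net of projections $f_i\in Q$ of trace $1$ such that $\|f_i\|_\ga\to0$ and $\|[T(x),f_i]\|_2\to0$ for all $x\in N$.

{\bf Moving the corner.} Choose $s_i=\eta_i\ot1$ with $\|s_i\|_\ga\to0$. By proposition~\ref{stab}(1) we may apply proposition~\ref{compare} with $P=Q^\ga$. We find partial isometries $w_i$ from $s_is_i^*$ to $f_i$ with $\|w_i\|_\ga\to0$. Then $r_i=w_is_i$ satisfies $r_i^*r_i=1_N$, $r_ir_i^*=f_i$ and $\|r_i\|_\ga\to0$. Define
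$$\vfi_i:N\to N:\quad\vfi_i(x)=r_i^*T(x)r_i.$$
These unital completely positive maps are asymptotically multiplicative in $\|\cdot\|_2$. By uniqueness of the tracial state, $\tau\vfi_i\to\tau$ pointwise. For $\om=\om_{\ze,\ze'}$ and $x,z\in N$, formula (\ref{impl}) gives
$$\tau\bigl(z^*\be_\om(\vfi_i(x))\bigr)=\bigl\langle\ga(T(x))U_\ga(\ze\ot r_i),\,U_\ga(\ze'\ot r_i)\cdot z\bigr\rangle .$$
By (\ref{allvec}) we may delete both occurrences of $U_\ga$, with an error tending to $0$ uniformly for $\|z\|\le1$. Because $T$ is equivariant, what remains is $\tau(z^*\vfi_i(\al_\om(x)))$. Taking $z=\vfi_i(y)$ we obtain
$$\tau\bigl(\vfi_i(y)^*\be_\om(\vfi_i(x))\bigr)\to\tau(y^*\al_\om(x))\quad\text{for all }x,y\in N.$$

Let $A\subset N$ be a unital matrix algebra. Approximate matrix units are close to exact ones, and unital embeddings of $A$ into $N$ are unitarily conjugate. So there are $u_i\in U(N)$ with $\|\vfi_i(x)-u_ixu_i^*\|_2\to0$ for all $x\in A$. Then $\tau(y^*(\be\cdot u_i)_\om(x))\to\tau(y^*\al_\om(x))$ for all $x,y\in A$ and $\om\in M_*$. Letting $A$ increase to $N$ proves the proposition.
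\end{proof}

\begin{proof}[{\bf Proof of theorem~\ref{main}(1).}]
Let $\al$ and $\be$ be outer actions on $N=\cR$. Fix a metric on $\cA$, and complete metrics on the Polish groups $\operatorname{Aut}(N)$ and $U(M\ot N)$.

We construct outer actions $\al_n$, finite sets $F_n\subset U(N)$, numbers $\eps_n>0$ and open sets $\cV_n$ containing $\al_n$ and $\al_{n+1}$. The set $\cV_n$ will have diameter less than $2^{-n}$ and will satisfy proposition~\ref{vanish} for $(\al_n,F_n,\eps_n)$. We choose $F_n$, $\eps_n$ and $\cV_n$ as soon as $\al_n$ is known, in a way specified below.

Put $\al_0=\al$. By proposition~\ref{dense} we can choose a conjugate $\al_1$ of $\be$ in $\cV_0$. Suppose that $\al_{n+1}\in\cV_n$ and $\cV_{n+1}$ have been chosen. By proposition~\ref{dense} again there is a unitary $u_n$ such that
$$\al_{n+2}:=\al_n\cdot u_n\in\cV_n\cap\cV_{n+1}.$$
Write $u_n=w_nv_n$, with $\|w_n\|_{\al_n}<\eps_n$ and $\|v_nxv_n^*-x\|_2<\eps_n$ for $x\in F_n$.

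Let $n$ be even. Starting from $a_0=b_0=1$, define
$$b_{n+2}=b_nv_n,\qquad a_{n+2}=a_nb_nw_nb_n^*,\qquad c_n=(1\ot a_n^*)\al(a_n).$$
Then $\al_n=\al\cdot a_nb_n$. The unitary $c_n$ is an $\al$-cocycle with $\al\cdot a_n=\Ad c_n\circ\al$, and
$$c_{n+2}=(\io\ot\Ad b_n)\bigl((1\ot w_n^*)\al_n(w_n)\bigr)\,c_n.$$
The unitary $(1\ot w_n^*)\al_n(w_n)$ moves the separating vector $\ze_0\ot1$ by less than $\eps_n$. Since $b_n$ and $c_n$ are known before $F_n$ and $\eps_n$ are chosen, we can make this choice such that $c_{n+2}$ is within $2^{-n}$ of $c_n$ and $\Ad b_{n+2}$ is within $2^{-n}$ of $\Ad b_n$.

Then $c_n$ converges to an $\al$-cocycle $c$, and $\Ad b_n$ converges to an automorphism $\theta$. So the even terms $\al_n$ converge to $(\io\ot\theta^{-1})\circ\Ad c\circ\al\circ\theta$. Making the same choices for odd $n$, the odd terms converge to an action which is cocycle conjugate to $\be$. The two limits are equal, because the diameters of the $\cV_n$ tend to $0$.
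\end{proof}

\section{Existence of outer actions}\label{exist}
By \cite{V2}, a quantum group which acts outerly on an injective factor is co-amenable. In this section we suppose that $(M,\de)$ is co-amenable and prove the converse. We first construct an outer action on a semifinite factor, and then cut it down to a finite corner.

Put $Y=W^*$. For a normal state $\vfi$ on $B(H)$ or on $\hat M$ define
$$\Psi_\vfi:B(H)\to B(H):\quad\Psi_\vfi(b)=(\io\ot\vfi)\bigl(Y(b\ot1)Y^*\bigr).$$
The set of common fixed points of these maps is $M'$. We also have $\Psi_\nu\Psi_\mu=\Psi_{(\nu\ot\mu)\hat\de}$.

\begin{lemma}\label{folner}
Let $\psi_1,\dots,\psi_l\in B(H)_*$ vanish on $M'$ and let $\delta>0$. There is a normal state $\vfi=\Tr(D\,\cdot)$ on $B(H)$ such that $\|D^{1/2}\|_{\Ad Y}<\delta$ and $\|\psi_j\Psi_\vfi\|<\delta$ for all $j$.
\end{lemma}
\begin{proof}
For unit vectors $\eta\in L$ and $\hat\eta\in H$, consider $\xi=(Y^{\pi'})^*(\eta\ot\hat\eta)$ as a Hilbert--Schmidt operator from $\bar L$ to $H$. Put $D=\xi\xi^*$. The implementation of the action $\Ad(\bar X\oplus Y)$ on $B(\bar L\oplus H)$ acts on such operators as $Y_{13}X_{12}$. So (\ref{fell}) and proposition~\ref{markov}(2) give
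$$\|D^{1/2}\|_{\Ad Y}\le\sqrt2\,\|(X-1)(\ze_0\ot\eta)\|,$$
whatever $\hat\eta$ is.

Write $\mu=\om_{\hat\eta}$, $V_\pi=(\io\ot\pi)(V)$ and $V_{\pi'}=(\io\ot\pi')(V)$. We have $\vfi(z)=(\om_\eta\ot\mu)(Y^{\pi'}(1\ot z)(Y^{\pi'})^*)$ and $Y_{23}Y_{13}=V_{12}Y_{13}V_{12}^*$. Hence
$$\psi_j\Psi_\vfi(b)=\chi_j\bigl((\Psi_\mu\ot\io)(V_{\pi'}^*(b\ot1)V_{\pi'})\bigr),$$
where $\chi_j$ is the functional $(\psi_j\ot\om_\eta)\circ\Ad V_{\pi'}$ on $B(H)\ot\pi'(M)$.

Let $\mu$ run through the asymptotically invariant states on $\hat M$ given by co-amenability. These are vector states, since $\hat M$ is in standard form. If $\chi=\chi'-\chi'(\Psi_\nu\ot\io)$, then $\|\chi(\Psi_\mu\ot\io)\|\to0$. Such functionals span a dense subspace of the space of normal functionals vanishing on $M'\ot\pi'(M)$. Therefore
$$\limsup_\mu\|\psi_j\Psi_\vfi\|\le\bigl\|\chi_j|_{M'\ot\pi'(M)}\bigr\|.$$

It remains to see that the right hand side tends to $0$ along the net $(\eta_i)$. By (A2) for $\Si V^*\Si$ we have $\|V_{\pi'}^*(\ze\ot\eta_i)-V_\pi(\ze\ot\eta_i)\|\to0$ for all $\ze\in H$. So $\chi_j$ is asymptotically equal in norm to $(\psi_j\ot\om_{\eta_i})\circ\Ad V_\pi^*$. An element $z\in M'\ot\pi'(M)$ commutes with $V_\pi(M\ot1)V_\pi^*\subset M\ot\pi(M)$. Hence $V_\pi^*zV_\pi\in M'\ot B(L)$, and $\psi_j\ot\om_{\eta_i}$ vanishes on this algebra.
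\end{proof}

\begin{proposition}\label{itp}
There is a trace preserving outer action on an injective semifinite factor of type II.
\end{proposition}
\begin{proof}
Put $B=B(H)\ot\cR$ with the action $\Ad Y\ot\io$, and embed $L^\infty[0,1]$ in $\cR$ in a trace preserving way. We will choose states $\vfi_n=\Tr(D_n\,\cdot)$ from lemma~\ref{folner}. Put $d_n=d(D_n^{1/2})\in B$, as in proposition~\ref{markov}(3). This is a projection of trace $1$, the state $\Tr(d_n\,\cdot)$ restricts to $\vfi_n$ on $B(H)$, and $\|d_n\|_{\Ad Y}$ is as small as we wish.

Let $N$ be the von Neumann algebra generated by the left actions of the algebras $B_n=B^{\ot n}$ on $\bigotimes_n(L^2(B),d_n)$. It is an injective factor of type II. It has a trace satisfying $\Tr(y\ot d_{n+1}\ot d_{n+2}\ot\cdots)=\Tr(y)$ for $y\in B_n^+$, and this Hilbert space is $L^2(N)$.

Give the leg of $M$ the number $0$. Put $Y_n=Y_{01}\cdots Y_{0n}$ and $\be_n=\Ad Y_n$ on $B_n$. Then $\be_{n+1}$ extends $\be_n$. The implementation of $\be_n$ is
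$$U_n=Y_{01}\cdots Y_{0n}\,\bar Y_{0n}\cdots\bar Y_{01},$$
and we let it act on $H\ot L^2(N)$. Write $\Psi_n=\Psi_{\vfi_n}$, and let $(\psi_j)$ be dense in the space of normal functionals on $B(H)$ vanishing on $M'$. We choose the $\vfi_n$ inductively, with two requirements.
\begin{itemize}
\item The sequence $(U_n)$ converges strongly. This can be arranged by a diagonal argument. Indeed, by (\ref{allvec}) we can make $\|(U_n-U_{n-1})(\xi\ot d_n)\|<2^{-n}$ for all $\xi$ in any given finite subset of $H\ot L^2(B_{n-1})$.
\item We have $\|\psi_j\Psi_{k+1}\cdots\Psi_n\|<1/n$ for all $j,k<n$. This can be arranged because $\psi_j\Psi_{k+1}\cdots\Psi_{n-1}$ vanishes on $M'$.
\end{itemize}
The limit $U$ of the $U_n$ is an isometry satisfying the corepresentation identity, so it is unitary. Then $\be(x)=U(1\ot x)U^*$ defines an action on $N$ which extends all the $\be_n$. Formula (\ref{impl}) holds for $\be$ and $U$. For elements of the form $y\ot d_{n+1}\ot\cdots$ it follows by passing to the limit, and the general case follows by approximation. Letting $z$ in (\ref{impl}) run through finite projections increasing to $1$ shows that $\be$ preserves the trace.

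To prove outerness, let $z\in B(H)\ot N$ commute with $\be(N)$. Let $z_n\in B(H)\ot B_n$ be its slice by $\bigotimes_{k>n}\Tr(d_k\,\cdot)$. Then $z_n$ commutes with $Y_n(1\ot B_n)Y_n^*$. So $z_n=Y_n(b_n\ot1)Y_n^*$ with $b_n\in B(H)$ and $\|b_n\|\le\|z\|$. Slicing $z_{n+1}$ gives $b_n=\Psi_{n+1}(b_{n+1})$. Hence
$$|\psi_j(b_k)|=|\psi_j\Psi_{k+1}\cdots\Psi_n(b_n)|\le\|z\|/n$$
for all large $n$. So all $b_k$ lie in $M'$, and then they are all equal. Since $z_n\to z$ weakly, we get $z\in M'\ot1$. By lemma~\ref{outer}, $\be$ is outer.
\end{proof}

\begin{proof}[{\bf Proof of theorem~\ref{main}(2).}]
Take $(N,\be)$ from proposition~\ref{itp} and form its stabilization $(Q,\ga)$. Let $q\in N$ be a projection of trace $1$, and let $p_i\in B(L)$ be the projection onto $\C\eta_i$. Put $y_i=\be^\pi(q)(p_i\ot1)$. Because $\be^\pi(q)\in Q^\ga$ and $(\io\ot\Tr)\be^\pi(q)=1$, we have
$$\|y_i\|\le1,\qquad\|y_i\|_2=1,\qquad\|y_i\|_\ga=\|p_i\|_{\Ad X}\to0.$$
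From now on we replace $(Q,\ga)$ by $(Q\ot\cR,\ga\ot\io)$. This is still an outer action whose fixed point algebra is injective and has trivial relative commutant. By proposition~\ref{markov}(3), $Q$ now contains projections $e_n$ of trace $1$ with $\|e_n\|_\ga\to0$. After passing to a subsequence, proposition~\ref{compare} gives $v_n\in Q$ with
$$v_n^*v_n=e_{n+1},\qquad v_nv_n^*=e_n,\qquad\|v_n\|_\ga\le2^{-n}.$$

Put $e=e_1$, $r_n=v_1\cdots v_{n-1}$ and $c_n=\ga(r_n)(1\ot r_n^*)$. By (\ref{impl}),
$$\|(c_{n+1}-c_n)(\ze_0\ot e)\|\le\|v_n\|_\ga,\qquad\|(\ga(e_n)-1)(\ze_0\ot r_n^*)\|\le\|e_n\|_\ga .$$
The vector $\ze_0\ot e$ is cyclic in $H\ot eL^2(Q)$ for the commutant of $M\ot Q$. So $c_n$ converges strongly to some $c\in\ga(e)(M\ot Q)(1\ot e)$, and $(\ga(e_n)-1)(1\ot r_n^*)\to0$ strongly. It follows that $c^*c=1\ot e$. Passing to the limit in
$$(\io\ot\ga)(c_n)\,(c_n)_{23}=(\de\ot\io)\ga(r_n)\,\bigl(\ga(e_n)(1\ot r_n^*)\bigr)_{23}$$
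we also get $(\io\ot\ga)(c)\,c_{23}=(\de\ot\io)(c)$.

Therefore $Z=U_\ga^*c$ is an isometry in $M\ot B(eL^2(Q))$ with $(\de\ot\io)(Z)=Z_{13}Z_{23}$. So $Z$ is unitary, which means that $cc^*=\ga(e)$. Hence $\al(x)=c^*\ga(x)c$ defines an action on $eQe$. This is an injective II$_1$ factor, so it is isomorphic to $\cR$ \cite{C2}. The relative commutant of $\ga(eQe)$ in $\ga(e)(B(H)\ot Q)\ga(e)$ is $(M'\ot1)\ga(e)$, and $c$ commutes with $M'\ot1$. So $\al$ is outer by lemma~\ref{outer}.
\end{proof}

\section{Appendix}
We gather here three facts on von Neumann algebras in which no quantum group appears. The first two are essentially well known.

\begin{proposition}\label{markov}
Let $\Phi$ be a Markov map on $(Q,\Tr)$ and let $x,y\in Q\cap L^2(Q)$.
\begin{enumerate}
\item $\|\cdot\|_\Phi$ is a Hilbert seminorm satisfying $\|y^*\|_\Phi=\|y\|_\Phi\le2\|y\|_2$ and $\|xy\|_\Phi\le\|x\|\,\|y\|_\Phi+\|x\|_\Phi\|y\|$.
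\item If $x=x^*$ and $g$ is $1$-Lipschitz with $g(0)=0$, then $\|g(x)\|_\Phi\le\|x\|_\Phi$. Moreover $\|\,|y|\,\|_\Phi^2+\|\,|y^*|\,\|_\Phi^2\le2\|y\|_\Phi^2$.
\item Let $\|y\|\le1$ and $\|y\|_2=1$. Then the function $t\mapsto1_{(t,\infty)}(yy^*)$ defines a projection $d(y)\in Q\ot L^\infty[0,1]$ of trace $1$, and $\|d(y)\|_\Phi^2\le3\|y\|_\Phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the Stinespring bimodule $Q\ot_\Phi L^2(Q)$, the formulas $l(y)=y\ot1$ and $r(y)=1\ot y$ define isometries on $L^2(Q)$. Here $y\ot1$ is the limit of $y\ot p$ over the finite projections $p$. Then $\partial=l-r$ is a derivation with $\|\partial y\|=\|y\|_\Phi$. This gives the first statement, the invariance under the adjoint being clear from the definition.

For $x=x^*$ there is a positive measure $\mu$ on $\R^2\setminus\{0\}$ such that $\mu(E\times E')=\Tr(\Phi(1_E(x))1_{E'}(x))$, as in \cite[I.1]{C2}. Away from $0$, both of its marginals equal $\Tr(1_{\cdot}(x))$. So
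$$\|g(x)\|_\Phi^2=\int|g(a)-g(b)|^2\,d\mu(a,b)$$
whenever $g(0)=0$ and $g(x)\in L^2(Q)$. This gives the Lipschitz estimate. Applying it to the absolute value of $\left(\begin{smallmatrix}0&y^*\\y&0\end{smallmatrix}\right)$ gives the rest of the second statement. Finally, with $x=|y^*|$,
$$\|d(y)\|_\Phi^2=\int|a^2-b^2|\,d\mu(a,b)\le2\|x\|_\Phi\|x\|_2\le2\sqrt2\,\|y\|_\Phi .\qedhere$$
\end{proof}

\begin{proposition}\label{mart}
Let $P\subset Q$ be generated by an increasing sequence of unital finite dimensional subalgebras $A_n$. Let $E_n:Q\to A_n'\cap Q$ be the average over the unitary group of $A_n$. Then
$$\lim_n\|\psi\circ E_n\|=\|\psi|_{P'\cap Q}\|\quad\text{for all }\psi\in Q_*.$$
Every injective $P$ is of this form, and $E_n$ is the average of $\Ad u$ over a finite group of unitaries $u\in A_n$.
\end{proposition}
\begin{proof}
We have $\|\psi\circ E_n\|=\|\psi|_{A_n'\cap Q}\|$. The unit balls of the algebras $A_n'\cap Q$ are weak$^*$ compact and decrease to the unit ball of $P'\cap Q$. This gives the formula. Injective algebras are approximately finite dimensional by Connes' theorem, see \cite[XVI.1.5]{T}. For the last statement, take any finite group of unitaries which spans $A_n$.
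\end{proof}

\begin{proposition}\label{signs}
Let $\Phi_n$ be Markov maps on $(Q_n,\Tr)$, let $p_n\in Q_n$ be projections with $1\le\Tr(p_n)\le2$ and let $\cU$ be a free ultrafilter. Then
$$\cQ_0=\Bigl\{(y_n)\in\prod\nolimits_\cU p_nQ_np_n\Bigm|\lim\nolimits_\cU\|y_n\|_{\Phi_n}=0\Bigr\}$$
is a von Neumann subalgebra of the tracial ultraproduct, possibly with a smaller unit.

Let $S_n$ be uniformly bounded operators on $L^2(p_nQ_np_n)$ such that $\lim_\cU\|S_ny_n\|_2=0$ for all $(y_n)\in\cQ_0$. Let $(y_{n,i})_i$ be finite families in $p_nQ_np_n$ with
$$\textstyle\sum_iy_{n,i}^*y_{n,i}\le1,\qquad\sum_iy_{n,i}y_{n,i}^*\le1,\qquad\lim_\cU\sum_i\|y_{n,i}\|_{\Phi_n}^2=0.$$
Then $\lim_\cU\sum_i\|S_ny_{n,i}\|_2^2=0$.
\end{proposition}
\begin{proof}
By proposition~\ref{markov}(1), $\cQ_0$ is a $*$-algebra whose unit ball is $\|\cdot\|_2$-closed. This proves the first statement.

Passing to real and imaginary parts, we may suppose that the $y_{n,i}$ are self-adjoint with $\sum_iy_{n,i}^2\le1$. Let $x_n=\sum_i\pm y_{n,i}$, with independent random signs. Then
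$$\mathbb{E}\|x_n\|_{\Phi_n}^2=\sum_i\|y_{n,i}\|_{\Phi_n}^2,\qquad\mathbb{E}\|S_nx_n\|_2^2=\sum_i\|S_ny_{n,i}\|_2^2.$$
Expanding the fourth power gives $\mathbb{E}\Tr(x_n^4)\le3\Tr\bigl((\sum_iy_{n,i}^2)^2\bigr)\le6$.

For $C>0$ let $x_n^C$ be the truncation of $x_n$ to $[-C,C]$. Then $\mathbb{E}\|x_n-x_n^C\|_2^2\le6/C^2$. By proposition~\ref{markov}(2), $\|x_n^C\|_{\Phi_n}$ tends to $0$ in probability along $\cU$. The hypothesis on $S_n$ implies that
$$\lim\nolimits_\cU\,\sup\{\|S_ny\|_2\mid y\in p_nQ_np_n,\ \|y\|\le C,\ \|y\|_{\Phi_n}\le\delta_n\}=0$$
whenever $\lim_\cU\delta_n=0$. So $\lim_\cU\mathbb{E}\|S_nx_n^C\|_2^2=0$. Letting $C\to\infty$ ends the proof.
\end{proof}

\end{document}
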